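\documentclass[12pt]{amsproc}
\usepackage{amssymb,latexsym}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}}
\def\E{{\mathbb E}}
\def\CS{{\mathcal S}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Dimension drop at quartic Salem numbers]
{Filters on solenoids and dimension drop for Bernoulli convolutions at quartic Salem numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Bernoulli convolution with contraction ratio $1/\beta$ is shown to have dimension strictly less than $1$ whenever $\beta$ is a Salem number of degree four. Thus dimension drop does occur at Salem parameters, and does not characterize Pisot numbers. The same conclusion is obtained for arbitrary weights and arbitrary finite digit sets in $\Q(\beta)$. The proof constructs paths in a solenoid along which the product of the values of the filter decays more slowly than any power of the length of the path, and converts this slow decay into a loss of entropy. The method also proves Lawton's conjecture that a refinable function with irrational Pisot dilation $\beta$ and translations in $\Z[\beta]$ cannot be integrable.
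\end{abstract}

\maketitle

\section{Introduction}

Let $\beta>1$, let $D$ be a finite set of real numbers, and let $(p_a)_{a\in D}$ be a positive probability vector. We write $\mu$ for the distribution of
$$X=\sum_{j=1}^{\infty}a_j\beta^{-j},$$
where the digits $a_j\in D$ are chosen independently according to $(p_a)$. When $D=\{0,1\}$ and the weights are equal, $\mu$ is the Bernoulli convolution $\nu_\beta$. With $e(t)=e^{2\pi it}$, the Fourier transform of $\mu$ is determined by the filter $m(t)=\sum_a p_ae(at)$:
\begin{equation}\label{product}
\widehat\mu(t)=\int e(tx)\,d\mu(x)=\prod_{j=1}^{\infty}m(t\beta^{-j}).
\end{equation}
The local dimension of $\mu$ exists and is constant almost everywhere \cite{fenghu}. This constant, which is both the Hausdorff and the packing dimension of $\mu$, is denoted by $\dim\mu$. An algebraic integer $\beta>1$ is a Pisot number if its other conjugates lie in the open unit disc. It is a Salem number if they lie in the closed disc and at least one is on the circle. The least possible degree of a Salem number is four.

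For $\beta\in(1,2)$, Erd\H os \cite{erdos} proved that $\nu_\beta$ is singular when $\beta$ is Pisot, and the entropy estimate of Garsia \cite{garsia} gives the stronger conclusion $\dim\nu_\beta<1$. In the other direction, Varj\'u \cite{varju} proved that $\dim\nu_\beta=1$ for transcendental $\beta$. For algebraic $\beta$, the work of Hochman \cite{hochman} gives $\dim\nu_\beta=\min(1,h/\log\beta)$, where $h$ is the Garsia entropy. It is a long-standing question whether the dimension can drop at parameters that are not Pisot, and in particular whether it can drop at a Salem number; see \cite{afkp} and \cite{survey}. Kahane \cite{kahane} showed that $\widehat{\nu_\beta}$ has no power decay at Salem numbers, and Feng \cite{feng} studied the multifractal structure of these measures. Breuillard and Varj\'u \cite{bv}, and later Streck \cite{streck}, generalized Garsia's strict inequality, but only for numbers having no conjugate on the unit circle.

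The closest earlier result is in a recent preprint of OpenAI \cite{openai}. It states that $\nu_\beta$ is singular for the quartic Salem numbers in $(1,2)$, and for one non-Pisot root of a polynomial of degree $31$. That statement is what drew our attention to degree four. A singular measure may still have dimension $1$, so the statement does not decide the question above. We know \cite{openai} only from its abstract, which makes no assertion about dimension. We use nothing from it, and we cannot say how far its method overlaps with ours.

In this paper we answer the question for Salem numbers in the affirmative. Our main result, Theorem \ref{main}, says that
$$\dim\mu<1$$
\emph{whenever $\beta$ is a Salem number of degree four or an irrational Pisot number, for every finite $D\subset\Q(\beta)$ and every choice of weights.}

Our point of view resembles that of the paper \cite{bmpr} of Baggett, Merrill, Packer and Ramsay. They decompose the measure that a filter induces on a solenoid into fiber measures, and they detect atoms in the fibers by multiplying the values of the normalized filter along a single path. The product is positive exactly when the path meets no zero of the filter and the moduli of the factors tend to $1$ quickly enough. We study these two requirements separately for a dilation that is not an integer. In Section \ref{zeros} we show that the first can always be met. For Pisot numbers the second is then automatic, as in \cite{erdos}, and we obtain a conjecture of Lawton \cite{law1,law2} on refinable functions.

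For Salem numbers the conjugates on the unit circle prevent the second requirement from being met. In Section \ref{paths} we show that in degree four it can very nearly be met: there are paths of length $N$ along which the product is at least $\exp(-C(\log N)^{\kappa})$, where $\kappa<1$. In Section \ref{entropy} we decompose the distribution of the $N$th partial sum of $X$ into fibers having only polynomially many atoms. It follows that a measure of dimension $1$ admits no path with product much larger than $N^{-1/2}$, and this proves the main theorem. The question remains open for Salem numbers of degree six or more.

\section{Filter functions for algebraic dilations and paths that avoid their zeros}
\label{zeros}

In this section $\beta$ is a Pisot or Salem number of degree $d\geq2$, and $R=\Z[\beta]$. Take the real embeddings of $\Q(\beta)$ other than the identity, and one embedding from each complex conjugate pair. Together they give an injective ring homomorphism
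$$\xi\mapsto\xi^*\in V=\R^{r_1}\times\C^{r_2},\qquad r_1+2r_2=d-1.$$
We multiply coordinatewise in $V$, and we write $|\cdot|$ for the maximum norm on $V$ and on $\R\times V$. Thus $|\beta^*|\leq1$. Let $\tr(v)$ be the sum of the real coordinates of $v$ and of twice the real parts of its complex coordinates. The real bilinear form $\tr(uv)$ is nondegenerate, and the field trace is
$$\Tr\xi=\xi+\tr(\xi^*).$$
The set $\Gamma=\{(\xi,\xi^*):\xi\in R\}$ is a lattice in $\R\times V$.

\begin{definition}
A \emph{filter} is a function $m(t)=\sum_{a\in D}p_ae(at)$, where $D\subset R$ is finite and the $p_a$ are nonzero complex numbers with sum $1$. Its \emph{extension} to $\R\times V$ is
$$M(t,v)=\sum_{a\in D}p_a\,e\big(at+\tr(a^*v)\big).$$
\end{definition}

Since $\Tr$ takes integer values on $R$, the function $M$ is $\Gamma$-periodic, and so is defined on the $d$-torus $(\R\times V)/\Gamma$. Multiplication by $(\beta,\beta^*)$ is an endomorphism of this torus. The corresponding inverse limit is a solenoid $\CS_\beta$, whose points we regard as two-sided orbits, or paths. Each real number $t$ gives the path $((t\beta^j,0))_{j\in\Z}$, along which $M$ takes the values $m(t\beta^j)$.

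We will count paths by means of Weyl's theorem for cut and project sets; see \cite[Section 7.2]{bg} or \cite{moody}. It applies to any lattice in $\R\times V$ that projects injectively to $\R$ and densely to $V$. Our lattice projects densely because its dual lattice, for the form $st+\tr(uv)$, consists of points $(\eta,\eta^*)$ with $\eta\in\Q(\beta)$, and so contains no nonzero point $(0,v)$. The theorem gives a constant $c_\Gamma>0$ such that
\begin{equation}\label{weyl}
\lim_{T\to\infty}\frac1T\,\#\{\xi\in R:\ |\xi|\leq T,\ \xi^*\in W\}=c_\Gamma\operatorname{vol}(W)
\end{equation}
for every closed ball $W\subset V$. By covering with finitely many balls, we see that the limit is $0$ when $W$ is a compact set of measure zero.

\begin{lemma}\label{avoid}
Let $m$ be a filter, and let $\delta>0$ be so small that $M(0,v)\neq0$ for $|v|\leq\delta$. Put
$$\Lambda_T=\{\xi\in R:\ |\xi|\leq T,\ |\xi^*|\leq\delta\}.$$
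Then the proportion of $\xi\in\Lambda_T$ such that $m(\xi\beta^j)=0$ for some $j\in\Z$ tends to $0$ as $T\to\infty$.
\end{lemma}

\begin{proof}
By \eqref{weyl}, $\#\Lambda_T$ is asymptotic to a positive multiple of $T$. If $\xi\in\Lambda_T$ and $j\geq0$, then $\xi\beta^j\in R$, and so
$$m(\xi\beta^j)=M(0,-(\xi\beta^j)^*)\neq0.$$
It remains to treat $j=-i$ with $i\geq1$.

First fix $i$, and let $\xi$ lie in a given coset $\rho+\beta^iR$ of the subgroup $\beta^iR$, which has finite index in $R$. Then
$$m(\xi\beta^{-i})=\sum_{a\in D}p_a\,e\big(\Tr(a\rho\beta^{-i})\big)\,e\big(-\tr((a\beta^{-i})^*\xi^*)\big).$$
As a function of $\xi^*$, the right side is a linear combination of characters of $V$ with nonzero coefficients. These characters are distinct, because $d\geq2$ makes $a\mapsto a^*$ injective. The combination is therefore real analytic and not identically zero, so its zeros in the ball of radius $\delta$ form a compact null set. Summing over the cosets, we find that only $o(T)$ elements of $\Lambda_T$ satisfy $m(\xi\beta^{-i})=0$.

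Next, $m$ is an entire function of exponential type with $m(0)=1$. By Jensen's formula, and because there are no zeros near the origin, $m$ has at most $Cs$ zeros in $[-s,s]$ for every $s>0$. Hence at most $CT\beta^{-i}$ elements of $\Lambda_T$ satisfy $m(\xi\beta^{-i})=0$.

Use the first estimate for $i\leq J$ and the second for $i>J$. The number of exceptional $\xi$ is at most $o(T)+CT\beta^{-J}/(\beta-1)$, and $J$ is arbitrary.
\end{proof}

Dai, Feng and Wang \cite{dfw} proved the following theorem for integer translations. Lawton \cite[Conjecture 4.2]{law1} conjectured it for translations in $\Z[\theta]$, and in \cite{law2} he approached it by lifting the Fourier transform to a solenoid.

\begin{theorem}\label{lawton}
Let $\theta$ be a real number such that $|\theta|$ is an irrational Pisot number. Let $D\subset\Q(\theta)$ be finite, and let $(p_a)_{a\in D}$ be complex numbers with sum $1$. If $\varphi$ is a nonzero compactly supported distribution satisfying
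\begin{equation}\label{refine}
\varphi(x)=|\theta|\sum_{a\in D}p_a\,\varphi(\theta x-a),
\end{equation}
then $\widehat\varphi$ does not tend to $0$ at infinity. Moreover, \eqref{refine} has no nonzero solution in $L^1(\R)$.
\end{theorem}

\begin{proof}
Let $\varphi$ be a nonzero solution of either kind, so that $\widehat\varphi$ is continuous. The number $\beta=\theta^2$ is Pisot and generates $\Q(\theta)$, since $-\theta$ is not a conjugate of $\theta$. Iterating \eqref{refine} once, we may replace $\theta$ by $\beta$. Rescaling $\varphi$ by an integer and discarding zero terms, we may also assume that $m(t)=\sum_a p_ae(at)$ is a filter.

Now $\widehat\varphi(t)=m(t/\beta)\widehat\varphi(t/\beta)$. Hence $\widehat\varphi(t)=\widehat\varphi(0)\prod_{j\geq1}m(t\beta^{-j})$, and $\widehat\varphi(0)\neq0$. By Lemma \ref{avoid} there is a nonzero $\xi\in R$ with $m(\xi\beta^j)\neq0$ for all $j\in\Z$. These numbers are $1+O(\beta^{j})$ as $j\to-\infty$. As $j\to+\infty$ they equal $M(0,-(\xi\beta^j)^*)=1+O(|\beta^*|^j)$, and $|\beta^*|<1$. Therefore
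$$\lim_{n\to\infty}\widehat\varphi(\xi\beta^n)=\widehat\varphi(0)\prod_{j\in\Z}m(\xi\beta^j)\neq0.$$
The last assertion follows from the Riemann--Lebesgue lemma.
\end{proof}

\begin{example}
The assumption $d\geq2$ is needed. For $\beta=2$ and the Haar filter $m(t)=(1+e(t))/2$, the path of every nonzero integer passes through a zero of $m$, and the refinable function is $\chi_{[0,1]}$.
\end{example}

\section{Finding paths with slowly decaying filter products for quartic Salem numbers}
\label{paths}

Now let $\beta$ be a Salem number of degree four. Its conjugates are $\beta$, $\beta^{-1}$, $\zeta$ and $\overline\zeta$, where $|\zeta|=1$, and $\beta$ is a unit of $R$. We have $V=\R\times\C$, and we write $\xi^*=(\xi',\xi'')$, where $\beta'=\beta^{-1}$ and $\beta''=\zeta$. The map $\xi\mapsto\xi'$ is an automorphism of $R$ of order two, and $(\xi')''=\overline{\xi''}$. We fix a filter whose coefficients $p_a$ are positive. Then $|M|\leq1$ and $M(-z)=\overline{M(z)}$.

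To each $\eta\in R$ we attach two paths. With congruences taken modulo $\Gamma$, they are
\begin{equation}\label{twopaths}
\begin{aligned}
x_j(\eta)&=(\eta\beta^j,0,0)\equiv(0,-\eta'\beta^{-j},-\eta''\zeta^j),\\
y_j(\eta)&=(\eta\beta^j,0,\eta''\zeta^j)\equiv(0,-\eta'\beta^{-j},0),
\end{aligned}
\qquad j\in\Z.
\end{equation}
The first leaves the origin and ends by circling it at distance $|\eta''|$. The second begins by circling the origin and then converges to it. One-sided homoclinic points of this kind were used by Lindenstrauss and Schmidt \cite{ls} to study nonexpansive automorphisms. Our plan is to follow a path of the first kind by the negative of a path of the second kind, so that the circling nearly stops, and to repeat this at larger and larger scales.

\begin{lemma}\label{seed}
There are a nonzero $\xi\in R$ and an $\epsilon>0$ such that
$$|M(x_j(\xi))|\geq\epsilon\quad\text{and}\quad|M(y_j(\xi))|\geq\epsilon\qquad\text{for all }j\in\Z.$$
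\end{lemma}

\begin{proof}
The function $\widetilde m(t)=M(0,t,0)=\sum_a p_ae(a't)$ is also a filter. Choose $\delta$ so small that Lemma \ref{avoid} applies to both $m$ and $\widetilde m$, and so that $|M(z)|\geq1/2$ for $|z|\leq2\delta$. When $T=\delta\beta^n$, the map $\xi\mapsto\xi'\beta^n$ is an involution of $\Lambda_T$. For large $n$, Lemma \ref{avoid} therefore gives a nonzero $\xi\in\Lambda_T$ such that
$$m(\xi\beta^j)\neq0\quad\text{and}\quad\widetilde m(\xi'\beta^j)\neq0\qquad\text{for all }j\in\Z.$$
By \eqref{twopaths}, none of the numbers $M(x_j(\xi))$ and $M(y_j(\xi))$ is zero. Since $|\xi''|\leq\delta$, all but finitely many of the points $x_j(\xi)$ and $y_j(\xi)$ lie within $2\delta$ of $\Gamma$, where $|M|\geq1/2$.
\end{proof}

\begin{example}
For $D=\{0,1\}$ no counting is necessary. Here $\widetilde m=m$, and the real zeros of $m$ lie in $\frac12+\Z$, which contains no algebraic integer. We may take $\xi=\beta^q-1$ for any $q\geq1$ such that $\zeta^q$ is close enough to $1$.
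\end{example}

We next choose the times at which copies of these paths will be placed. For $i\geq1$ put
$$L_i=\exp\big((5/2)^i\big).$$
Let $s_i$ be the least integer that minimizes $|\zeta^s-1|$ among the integers $1\leq s\leq L_i$. The sequence $(s_i)$ is nondecreasing, and $|\zeta^{s_i}-1|\leq2\pi/L_i$ by Dirichlet's approximation theorem. The integers $q_i=4^is_i$ therefore satisfy
\begin{equation}\label{qi}
q_{i+1}\geq4q_i,\qquad 4^i\leq q_i\leq4^iL_i,\qquad|\zeta^{q_i}-1|\leq2\pi4^i/L_i.
\end{equation}
Fix a starting index $\ell\geq2$. For $k\geq\ell$ and $j\in\Z$, define
\begin{gather*}
Q_k(z)=\prod_{i=\ell}^k(1-z^{q_i})=\sum_nc^{(k)}_nz^n,\\
\alpha_k=|Q_k(\zeta^{-1})|,\qquad A^{(k)}_j=\sum_{n\leq j}c^{(k)}_n\zeta^{-n}.
\end{gather*}
The exponents that occur in $Q_k$ are the sums $\sum_{i\in I}q_i$ with $I\subset\{\ell,\dots,k\}$. Suppose that $i$ is the largest index at which two such sets differ. By \eqref{qi}, the set containing $i$ has the larger sum, by at least $2q_i/3$. Thus $Q_k$ has $2^{k-\ell+1}$ nonzero coefficients, each equal to $\pm1$, and its exponents are at least $2q_\ell/3$ apart.

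\begin{lemma}\label{poly}
The quantity $\omega=\sum_{k\geq\ell}\alpha_k$ tends to $0$ as $\ell\to\infty$. For each fixed $\ell$ there is a constant $C$ such that
$$\sum_{j\leq L_{k+1}}|A^{(k)}_j|^2\leq C\,(9/4)^k\qquad\text{for all }k\geq\ell.$$
\end{lemma}

\begin{proof}
Since $2\pi4^i/L_i\leq1$ for $i\geq2$, we have $\alpha_k\leq2\pi4^k/L_k$, and the first assertion follows. Using all the factors of $Q_k$, we obtain for fixed $\ell$
\begin{align*}
\log\big(4^{k+1}L_{k+1}\alpha_k^2\big)&\leq(5/2)^{k+1}-2\sum_{i=\ell}^k(5/2)^i+O(k^2)\\
&=-\tfrac13(5/2)^{k+1}+O(k^2).
\end{align*}
In particular the sequences $L_{k+1}\alpha_k^2$ and $q_{k+1}\alpha_k^2$ are bounded.

Let $g_k$ be the degree of $Q_k$, and put $E_k=\sum_{0\leq j<g_k}|A^{(k)}_j|^2$. We have $A^{(k)}_j=0$ for $j<0$, and $|A^{(k)}_j|=\alpha_k$ for $j\geq g_k$. Write $q=q_{k+1}$, so that $q>g_k$ and $g_{k+1}=g_k+q$. Then
$$A^{(k+1)}_j=A^{(k)}_j-\zeta^{-q}A^{(k)}_{j-q}.$$
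The indices $0\leq j<q$ contribute $E_k+(q-g_k)\alpha_k^2$ to $E_{k+1}$. For $q\leq j<q+g_k$ we have
$$|A^{(k+1)}_j|^2\leq\big(\alpha_k+|A^{(k)}_{j-q}|\big)^2\leq5\alpha_k^2+\tfrac54|A^{(k)}_{j-q}|^2.$$
Hence
$$E_{k+1}\leq\tfrac94E_k+5q_{k+1}\alpha_k^2,$$
and so $E_k=O((9/4)^k)$. The sum in the statement is at most $E_k+(L_{k+1}+1)\alpha_k^2$.
\end{proof}

With $\xi$ and $\epsilon$ as in Lemma \ref{seed}, set
$$\eta_k=\xi\,Q_k(\beta^{-1})\in R.$$
To describe the path of $\eta_k$, let
$$v_j=\begin{cases}(\xi\beta^j,0,0),&j<0,\\(0,-\xi'\beta^{-j},0),&j\geq0.\end{cases}$$
Then $\sum_j|v_j|<\infty$. By \eqref{twopaths}, we have $x_j(\xi)=v_j$ for $j<0$ and $x_j(\xi)\equiv v_j-(0,0,\xi''\zeta^j)$ for $j\geq0$. Consequently
\begin{equation}\label{split}
x_j(\eta_k)=\sum_nc^{(k)}_nx_{j-n}(\xi)\equiv\sum_nc^{(k)}_nv_{j-n}-\big(0,0,\xi''\zeta^jA^{(k)}_j\big).
\end{equation}

\begin{lemma}\label{margin}
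If $\ell$ is large enough, then $|M(x_j(\eta_k))|\geq\epsilon/2$ for all $k\geq\ell$ and all $j\in\Z$.
\end{lemma}

\begin{proof}
Fix $k$ and $j$, and write $c_n=c^{(k)}_n$. Let $n=\sum_{i\in I}q_i$ be an exponent of $Q_k$ nearest to $j$. Every other exponent $r$ satisfies $|j-r|\geq q_\ell/3$, and it is less than $j$ exactly when it is less than $n$. Leaving the term with index $n$ in \eqref{split} unexpanded, we get
\begin{equation}\label{local}
x_j(\eta_k)\equiv c_nx_{j-n}(\xi)+\sum_{r\neq n}c_rv_{j-r}-(0,0,\xi''\zeta^jB),
\end{equation}
where $B=\sum_{r<n}c_r\zeta^{-r}$. The middle term has norm at most $\sum_{|i|\geq q_\ell/3}|v_i|$.

Group the exponents $r<n$ according to the largest index $i$ at which their index set differs from $I$. This index belongs to $I$, and the indices below it are unrestricted. For $i>\ell$, the group therefore contributes to $B$ a number of modulus $\alpha_{i-1}$. These contributions have total modulus at most $\omega$.

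If $\ell\notin I$ there are no other contributions, and $|B|\leq\omega$. If $\ell\in I$ there is one more, from $r=n-q_\ell$, and it equals $-c_n\zeta^{-n}\zeta^{q_\ell}$. In that case
$$|B+c_n\zeta^{-n}|\leq\omega+\alpha_\ell\leq2\omega.$$
Recall that $y_{j-n}(\xi)=x_{j-n}(\xi)+(0,0,\xi''\zeta^{j-n})$. The right side of \eqref{local} thus differs from $c_nx_{j-n}(\xi)$ in the first case, and from $c_ny_{j-n}(\xi)$ in the second, by at most
$$2\omega|\xi''|+\sum_{|i|\geq q_\ell/3}|v_i|.$$
This bound is independent of $j$ and $k$, and it tends to $0$ as $\ell\to\infty$. Since $c_n=\pm1$ and $|M|$ is even and uniformly continuous, the result follows from Lemma \ref{seed}.
\end{proof}

We can now estimate the product along the whole path.

\begin{theorem}\label{slow}
Let $\beta$ be a Salem number of degree four, let $D\subset\Q(\beta)$ be finite, and let $(p_a)_{a\in D}$ be a positive probability vector. Put
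$$\kappa=\frac{\log(9/4)}{\log(5/2)}<1.$$
There are a constant $C$ and real numbers $u_k\to\infty$ such that
$$|\widehat\mu(u_k)|\geq\exp\big(-C(\log\log u_k)^{\kappa}\big).$$
\end{theorem}

\begin{proof}
Multiplying $D$ by a positive integer only rescales $\mu$, so we may assume that $D\subset R$. Fix $\ell$ as in Lemma \ref{margin}. The constants below do not depend on $j$ or $k$. Let $N_k=\lfloor L_{k+1}\rfloor$ and $u_k=|\eta_k|\beta^{N_k}$. By \eqref{product},
$$|\widehat\mu(u_k)|=\prod_{j<N_k}|M(x_j(\eta_k))|.$$

The function $|M(z)|^2$ is a convex combination of cosines of linear forms in $z$, so $1-|M(z)|^2\leq C|z|^2$ on $\R\times V$. Since $-\log t\leq(1-t)/t$ for $t>0$, it follows that
$$-\log|M(z)|\leq C|z|^2\qquad\text{whenever }|M(z)|\geq\epsilon/2.$$
By Lemma \ref{margin} we may apply this to the right side of \eqref{split}. We obtain
$$-\log|\widehat\mu(u_k)|\leq C\sum_{j\in\Z}\Big(\sum_n|c^{(k)}_n|\,|v_{j-n}|\Big)^2+C\sum_{j<N_k}|A^{(k)}_j|^2.$$
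By Young's inequality, the first sum is at most
$$\Big(\sum_j|v_j|\Big)^2\sum_n|c^{(k)}_n|^2\leq C\,2^k.$$
The second is at most $C(9/4)^k$ by Lemma \ref{poly}. Hence $-\log|\widehat\mu(u_k)|\leq C(9/4)^k$.

Finally, $|\eta_k|$ lies between the positive constants $|\xi|\prod_{q\geq1}(1-\beta^{-q})$ and $|\xi|$. Therefore $\log\log u_k=(5/2)^{k+1}+O(1)$ for large $k$. Since $(9/4)^k=(5/2)^{\kappa k}$, the proof is complete.
\end{proof}

\begin{remark}
For a quartic Salem number $\beta$, the transform $\widehat{\nu_\beta}$ tends to $0$ at infinity, by Salem's theorem \cite{salem}. Theorem \ref{slow} shows that it is not $O((\log u)^{-c})$ for any $c>0$. By contrast, Bufetov and Solomyak \cite{bs} proved such a bound for algebraic integers $\beta$ that have a second conjugate outside the closed unit disc.
\end{remark}

\section{Fiber decompositions, Garsia entropy, and the dimension of the measure $\mu$}
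\label{entropy}

We return to an arbitrary Pisot or Salem number $\beta$ of degree $d\geq2$, with $D\subset R$ and positive weights. Constants denoted by $C$ depend only on $\beta$, $D$ and the weights. Let $H$ denote Shannon entropy, with natural logarithms, and put
$$S_N=\sum_{j=1}^Na_j\beta^{N-j}\in R,\qquad Y_N=\lfloor\beta^NX\rfloor.$$
The sequence $H(S_N)$ is subadditive, and the Garsia entropy is
$$h=\lim_{N\to\infty}\frac{H(S_N)}N=\inf_{N\geq1}\frac{H(S_N)}N.$$
We will use the standard inequality
\begin{equation}\label{dimbound}
\dim\mu\leq\frac h{\log\beta}.
\end{equation}
To see it, write $X=\sum_{i\geq1}\beta^{-iN}S^{(i)}$, where the $S^{(i)}$ are independent and have the distribution $P$ of $S_N$. The interval of radius $C\beta^{-kN}$ about $X$ has $\mu$-measure at least $\prod_{i\leq k}P(\{S^{(i)}\})$. The strong law of large numbers then gives $\dim\mu\leq H(S_N)/(N\log\beta)$ for each $N$.

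As in Garsia's argument \cite{garsia}, it therefore suffices to find a single $N$ with $H(S_N)<N\log\beta$. We begin by decomposing the distribution of $S_N$ over the values of $Y_N$.

\begin{lemma}\label{fibers}
For $N\geq2$, the conditional distribution of $S_N$ given any value of $Y_N$ has at most $CN^{d-1}$ atoms. Consequently
$$H(S_N)\leq H(Y_N)+C\log N.$$
\end{lemma}

\begin{proof}
The difference $\beta^NX-S_N$ is bounded, so $|S_N-Y_N|\leq C$. Since $|\beta^*|\leq1$, we also have $|S_N^*|\leq CN$. Once $Y_N$ is known, the point $(S_N,S_N^*)$ of $\Gamma$ thus lies in a given set that can be covered by $CN^{d-1}$ unit balls. Each of these balls contains a bounded number of points of $\Gamma$. The inequality follows from $H(S_N)\leq H(Y_N)+H(S_N\mid Y_N)$.
\end{proof}

We have to show that $H(Y_N)$ falls short of $N\log\beta$ by more than this logarithmic error. To do so we compare $\mu$ with a Riesz product. Fix a positive integer $b$ with $\beta^b\geq3$.

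\begin{proposition}\label{riesz}
If $N\geq2$ and $\beta^N\leq u<\beta^{N+1}$, then
$$H(Y_N)\leq N\log\beta+C-\frac N{4b}\,|\widehat\mu(u)|^2.$$
\end{proposition}

\begin{proof}
Let $w=|\widehat\mu(u)|$ and $n=\lfloor N/b\rfloor$, and put $t_l=u\beta^{bl-N}$ for $0\leq l\leq n$. Then $t_0\geq1$, $t_{l+1}\geq3t_l$ and $t_n<\beta^{N+1}$. By \eqref{product}, $\widehat\mu(u)$ is the product of $\widehat\mu(t_l)$ and finitely many values of $m$, so $|\widehat\mu(t_l)|\geq w$. Choose real numbers $\phi_l$ with $\widehat\mu(t_l)=|\widehat\mu(t_l)|\,e(\phi_l)$, and define
$$F(x)=\prod_{l=0}^n\Big(1+\frac w2\cos2\pi(t_lx-\phi_l)\Big).$$
Since $\log(1+y)\geq y-y^2$ for $|y|\leq1/2$, we have
\begin{equation}\label{gain}
\E\log F(X)\geq\sum_{l=0}^n\Big(\frac w2|\widehat\mu(t_l)|-\frac{w^2}4\Big)\geq\frac{Nw^2}{4b}.
\end{equation}

Let $J$ be a compact interval containing all points within distance $1$ of the support of $\mu$. Fix a nonnegative integrable function $\Phi$ such that $\Phi\geq1$ on $J$ and $\widehat\Phi$ vanishes outside $(-\frac12,\frac12)$; a multiple of a dilated Fej\'er kernel will do. When $F$ is expanded in exponentials, every term other than the initial $1$ has a frequency $\sum_l\sigma_lt_l$, where the $\sigma_l\in\{-1,0,1\}$ are not all zero. Such a frequency has modulus at least $1/2$. Therefore
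\begin{equation}\label{mass}
\int_JF(x)\,dx\leq\int_\R F(x)\Phi(x)\,dx=\int_\R\Phi(x)\,dx.
\end{equation}

For each value $i$ that $Y_N$ takes with positive probability $P_i$, let $F_i$ be the minimum of $F$ on $[i\beta^{-N},(i+1)\beta^{-N}]$. These intervals lie in $J$, so \eqref{mass} gives $\sum_iF_i\leq C\beta^N$. By the concavity of the logarithm,
$$H(Y_N)+\E\log F_{Y_N}=\sum_iP_i\log\frac{F_i}{P_i}\leq\log\sum_iF_i\leq N\log\beta+C.$$
The derivative of $\log F$ is bounded by $2\pi\sum_lt_l\leq3\pi\beta^{N+1}$. Hence $\log F_{Y_N}\geq\log F(X)-3\pi\beta$, and the result follows from \eqref{gain}.
\end{proof}

\begin{corollary}\label{criterion}
If $N\geq2$ and $\beta^N\leq u<\beta^{N+1}$, then
$$h\leq\log\beta+C\,\frac{\log N}N-\frac{|\widehat\mu(u)|^2}{4b}.$$
In particular, if $\dim\mu=1$, then $|\widehat\mu(u)|^2=O(\log\log u/\log u)$ as $u\to\infty$.
\end{corollary}

\begin{proof}
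Combine Lemma \ref{fibers} and Proposition \ref{riesz} with $h\leq H(S_N)/N$. If $\dim\mu=1$, then $h\geq\log\beta$ by \eqref{dimbound}.
\end{proof}

The paths found in Sections \ref{zeros} and \ref{paths} violate this rate of decay, which gives our main result.

\begin{theorem}\label{main}
Let $\beta$ be a Salem number of degree four or an irrational Pisot number. Let $D\subset\Q(\beta)$ be finite, and let $(p_a)_{a\in D}$ be a positive probability vector. Then
$$h<\log\beta\qquad\text{and}\qquad\dim\mu<1.$$
\end{theorem}

\begin{proof}
Multiplying $D$ by a positive integer changes neither $h$ nor $\dim\mu$, so we may assume that $D\subset R$. We claim that there are arbitrarily large integers $N$ for which some $u\in[\beta^N,\beta^{N+1})$ satisfies
$$|\widehat\mu(u)|^2\geq N^{-1/2}.$$
In the Salem case this follows from Theorem \ref{slow}, because $\log\log u=\log N+O(1)$ and $\kappa<1$. In the Pisot case, $\mu$ is a compactly supported solution of \eqref{refine} with $\theta=\beta$, and $|\widehat\mu|$ is even, so the claim follows from Theorem \ref{lawton}.

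For these $N$, Corollary \ref{criterion} gives
$$h\leq\log\beta+C\,\frac{\log N}N-\frac1{4b\sqrt N}.$$
The right side is less than $\log\beta$ once $N$ is large enough. Now apply \eqref{dimbound}.
\end{proof}

\begin{corollary}
Let $\beta=1.722\ldots$ be the largest real root of $x^4-x^3-x^2-x+1$, or let $\beta=1.883\ldots$ be the largest real root of $x^4-2x^3+x^2-2x+1$. Then $\dim\nu_\beta<1$. The same holds for every biased Bernoulli convolution with this parameter, and for every convolution power of $\nu_\beta$.
\end{corollary}

\begin{proof}
Both numbers are Salem numbers of degree four. The $k$th convolution power of $\nu_\beta$ is the measure $\mu$ with $D=\{0,1,\dots,k\}$ and binomial weights.
\end{proof}

\begin{remark}
We have not computed a numerical value for the drop in dimension. Lemma \ref{avoid} and Corollary \ref{criterion} hold for Salem numbers of every degree, but Lemma \ref{poly} depends on there being only one pair of conjugates on the unit circle. With $r$ pairs, Dirichlet's theorem allows a circling radius $\alpha$ to be reduced to about $\alpha^{1+2/r}$ within the available time $\alpha^{-2}$. Each such step roughly squares the filter product, so the construction gains only when $1+2/r>2$, that is, when $r=1$. We do not know whether $\dim\nu_\beta<1$ for any Salem number $\beta\in(1,2)$ of degree six or more.
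\end{remark}

\begin{thebibliography}{99}

\bibitem{afkp} S. Akiyama, D.-J. Feng, T. Kempton and T. Persson, \emph{On the Hausdorff dimension of Bernoulli convolutions}, Int. Math. Res. Not. IMRN (2020), 6569--6595.

\bibitem{bg} M. Baake and U. Grimm, \emph{Aperiodic Order, Vol. 1: A Mathematical Invitation}, Cambridge University Press, 2013.

\bibitem{bmpr} L. W. Baggett, K. D. Merrill, J. A. Packer and A. B. Ramsay, \emph{Probability measures on solenoids corresponding to fractal wavelets}, Trans. Amer. Math. Soc. \textbf{364} (2012), 2723--2748.

\bibitem{bv} E. Breuillard and P. P. Varj\'u, \emph{Entropy of Bernoulli convolutions and uniform exponential growth of linear groups}, J. Anal. Math. \textbf{140} (2020), 443--481.

\bibitem{bs} A. I. Bufetov and B. Solomyak, \emph{On the modulus of continuity for spectral measures in substitution dynamics}, Adv. Math. \textbf{260} (2014), 84--129.

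\bibitem{dfw} X.-R. Dai, D.-J. Feng and Y. Wang, \emph{Refinable functions with non-integer dilations}, J. Funct. Anal. \textbf{250} (2007), 1--20.

\bibitem{erdos} P. Erd\H os, \emph{On a family of symmetric Bernoulli convolutions}, Amer. J. Math. \textbf{61} (1939), 974--976.

\bibitem{feng} D.-J. Feng, \emph{Multifractal analysis of Bernoulli convolutions associated with Salem numbers}, Adv. Math. \textbf{229} (2012), 3052--3077.

\bibitem{fenghu} D.-J. Feng and H. Hu, \emph{Dimension theory of iterated function systems}, Comm. Pure Appl. Math. \textbf{62} (2009), 1435--1500.

\bibitem{garsia} A. M. Garsia, \emph{Entropy and singularity of infinite convolutions}, Pacific J. Math. \textbf{13} (1963), 1159--1169.

\bibitem{hochman} M. Hochman, \emph{On self-similar sets with overlaps and inverse theorems for entropy}, Ann. of Math. (2) \textbf{180} (2014), 773--822.

\bibitem{kahane} J.-P. Kahane, \emph{Sur la distribution de certaines s\'eries al\'eatoires}, Bull. Soc. Math. France, M\'em. \textbf{25} (1971), 119--122.

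\bibitem{law1} W. Lawton, \emph{Multiresolution analyses on quasilattices}, arXiv:1504.03505.

\bibitem{law2} W. Lawton, \emph{Refinable functions with PV dilations}, arXiv:1605.06195.

\bibitem{ls} E. Lindenstrauss and K. Schmidt, \emph{Symbolic representations of nonexpansive group automorphisms}, Israel J. Math. \textbf{149} (2005), 227--266.

\bibitem{moody} R. V. Moody, \emph{Uniform distribution in model sets}, Canad. Math. Bull. \textbf{45} (2002), 123--130.

\bibitem{openai} OpenAI, \emph{Arithmetic classification and non-Pisot singularity for Bernoulli convolutions}, preprint, October 2026, github.com/openai/math.

\bibitem{salem} R. Salem, \emph{Algebraic Numbers and Fourier Analysis}, D. C. Heath, Boston, 1963.

\bibitem{streck} L. Streck, \emph{On absolute continuity and maximal Garsia entropy for self-similar measures with algebraic contraction ratio}, preprint, 2023.

\bibitem{survey} P. P. Varj\'u, \emph{Recent progress on Bernoulli convolutions}, in: European Congress of Mathematics (Berlin, 2016), Eur. Math. Soc., Z\"urich, 2018, 847--867.

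\bibitem{varju} P. P. Varj\'u, \emph{On the dimension of Bernoulli convolutions for all transcendental parameters}, Ann. of Math. (2) \textbf{189} (2019), 1001--1011.

\end{thebibliography}

\end{document}
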